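# Hyperbolic Manifolds Are Not Real Algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no closed hyperbolic manifold is isometric to a real algebraic submanifold of a Euclidean space, in any codimension. More generally, a closed locally symmetric space has a real algebraic model if and only if its curvature is nonnegative. The obstruction comes from the reciprocal Lie connection of a parallelism, studied through its harmonic metric.

*Key words:* parallelism; Nash manifold; isometric embedding; locally symmetric space; flat connection; Higgs field

*MSC:* 14P20; 53C35; 53C05; 53C43

## 1 Introduction

This article asks which closed locally symmetric spaces can be described, metric included, by real polynomial equations. The question lies between two theorems of Nash. Every closed manifold is diffeomorphic to a component of a real algebraic set [15], and every closed analytic Riemannian manifold has an analytic isometric embedding in a Euclidean space [16]. Round spheres and products of circles have embeddings that are algebraic and isometric at once. Does a hyperbolic surface, or any closed hyperbolic manifold, have one?

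The classical obstructions concern small codimension. Hilbert excluded complete hyperbolic surfaces from $\mathbf R^3$ [9]. Chern, Kuiper and Otsuki excluded closed nonpositively curved $n$-manifolds from $\mathbf R^{2n-1}$ [5, 17]. Recently, isometric embeddings definable in an o-minimal structure have been studied in [8], and van Vliet [23] asks which tame Riemannian manifolds admit them. He observes that compact analytic manifolds do, by Nash's analytic theorem. Our question is the semialgebraic case for the most classical metrics. We do not know of a printed statement of it in this form, nor of an earlier obstruction for closed hyperbolic manifolds that holds in every codimension.

We start from an idea of Blázquez-Sanz and Casale [2]. The infinitesimal symmetries of an algebraic parallelism are usually transcendental, but they are the horizontal sections of an *algebraic* flat connection, the reciprocal connection, whose Galois group preserves the Lie bracket. In [2] this group decides whether a centerless parallelism is isogenous to an algebraic group. Here we apply the construction to the frame bundle of a locally homogeneous metric. If the metric were algebraic, its Killing fields would continue to a local system on a complex variety defined over $\mathbf R$. The Higgs field of that local system is real along the real locus, and this turns out to be incompatible with a noncompact semisimple symmetry.

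Section 2 gives the definitions and attaches a parallelism to a locally homogeneous metric. Section 3 constructs the real Higgs field. In Section 4 we show that a compact Nash manifold carries no Nash parallelism with noncompact Levi factor (Theorem 4.1), and deduce the classification.

**Theorem 4.3.** *A closed locally symmetric space is isometric to a Nash manifold with a Nash metric if and only if its sectional curvature is nonnegative.*

Nash manifolds include all components of nonsingular real algebraic sets, and the metric need not be the induced one. For induced metrics we get a version of Hilbert's theorem in arbitrary codimension.

**Corollary 4.5.** *No Nash submanifold of a Euclidean space of dimension at least two is complete with constant negative curvature.*

Section 5 applies the same method to other flat bundles. Milnor [13] found flat bundles with nonzero real Euler class, and Smillie [22] found flat tangent bundles with this property. None of them can be made algebraic.

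**Theorem 5.2.** *An oriented Nash flat vector bundle has zero real Euler class.*

The analytic input is the existence of pluriharmonic metrics, due to Corlette, Jost–Zuo and Mochizuki [6, 10, 14]. The use of the commutativity of the Higgs field to bound the rank of a harmonic map goes back to Sampson and Carlson–Toledo [19, 4], and Reznikov [18] used it to annihilate characteristic classes. Real structures on Higgs bundles are studied in [1]. What we add is the restriction to the real locus, where the Higgs field takes values in commutative subalgebras of a *real* Lie algebra. This is what reaches surfaces and the other Hermitian spaces (Remark 3.7).

Appendix A collects the facts we use on harmonic metrics. Appendix B constructs the models in nonnegative curvature.

## 2 Nash parallelisms

A *Nash manifold* is a connected semialgebraic $C^\infty$ submanifold of some $\mathbf R^N$. A map or tensor is *Nash* if it is $C^\infty$ with semialgebraic graph. Such objects are analytic, and their derivatives are again Nash. Our reference is [3].

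**Definition 2.1.** A Riemannian manifold is *algebraizable* if it is isometric to a Nash manifold with a Nash metric.

**Example 2.2.** A component of a nonsingular real algebraic subset of $\mathbf R^N$, with the induced metric, is algebraizable.

**Example 2.3.** Hyperbolic space is algebraizable, and its isometries are Nash. So a closed hyperbolic manifold has a finite atlas with Nash transition maps in which the metric is Nash. Semialgebraic bump functions then give it a semialgebraic model of class $C^k$ for every finite $k$. The obstruction we find is therefore global, and it requires $C^\infty$ regularity.

**Definition 2.4.** Let $\mathfrak g$ be a real Lie algebra. A *Nash parallelism of type $\mathfrak g$* on a Nash manifold $P$ is a $\mathfrak g$-valued Nash $1$-form $\omega$ which is an isomorphism on each tangent space and satisfies $d\omega+\frac12[\omega,\omega]=0$.

If $P$ is compact, the vector fields dual to $\omega$ are complete. Then $P=\Gamma\backslash G$ and $\omega=g^{-1}dg$, where $G$ is the simply connected group with Lie algebra $\mathfrak g$ and $\Gamma$ is discrete and cocompact.

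**Example 2.5.** The identity component of a real linear algebraic group has a Nash parallelism, its Maurer–Cartan form. In particular every semisimple type occurs on a noncompact Nash manifold.

The next statement uses Singer's description of the isometry group by curvature [21].

**Proposition 2.6.** *Let $M$ be a closed, locally homogeneous, algebraizable Riemannian manifold, and let $\mathfrak g$ be the Lie algebra of the isometry group of its universal cover. Then some compact Nash manifold has a Nash parallelism of type $\mathfrak g$.*

*Proof.* Take $M$ and its metric to be Nash, and let $n=\dim M$. The orthonormal frame bundle $O(M)$ is compact, and its components are Nash manifolds. The solder form and the Levi-Civita connection together give a Nash $1$-form $\eta$ on $O(M)$, with values in $\mathbf R^n\oplus\mathfrak{so}(n)$ and injective on each tangent space. The components of the tensors $\nabla^kR$ are Nash functions on $O(M)$.

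Let $I$ be the isometry group of $\widetilde M$, and fix a frame $f$ of $\widetilde M$. The map $g\mapsto gf$ embeds $I$ as a closed submanifold of $O(\widetilde M)$. Since $\widetilde M$ is analytic, complete and simply connected, $If$ is exactly the set of frames in which all the $\nabla^kR$ have the same components as in $f$ [12, Chapter VI, Theorem 7.2 and Corollary 6.4].

The image of $If$ in $O(M)$ is thus a compact submanifold, and it is the common zero set of a family of Nash functions. Rings of Nash functions are noetherian [3, Section 8.7], so this set is semialgebraic. Its component $P$ through the image of $f$ is a compact Nash manifold, equal to $(\pi_1M\cap I^0)\backslash I^0$.

Because $\eta$ is invariant under $I$, its restriction to $P$ is $\iota\circ\omega$, where $\omega$ is the left invariant Maurer–Cartan form and $\iota\colon\mathfrak g\to\mathbf R^n\oplus\mathfrak{so}(n)$ is a fixed linear injection. Hence $\omega$ is Nash. ∎

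## 3 Associated Higgs field

### 3.1 Nash flat bundles

**Definition 3.1.** Let $M\subset\mathbf R^N$ be a Nash manifold, with coordinate functions $x_i$. A *Nash flat bundle* on $M$ is the image $E$ of a Nash family of projection matrices $\Pi$, with a flat connection
$$\nabla=\Pi\circ d+\sum_i A_i\,dx_i,$$
where the $A_i=\Pi A_i\Pi$ are Nash matrices.

Every connection on $E$ with Nash coefficients in local Nash frames has this form. Indeed $\nabla-\Pi\circ d$ is a Nash tensor, and we can evaluate it on the orthogonal projections of the $\partial/\partial x_i$ to $TM$.

**Example 3.2.** Let $\omega$ be a Nash parallelism on $P$. In the trivialization $TP=P\times\mathfrak g$, its reciprocal connection is $d+\operatorname{ad}\omega$ [2, Proposition 4.2]. The horizontal sections are the infinitesimal symmetries of $\omega$.

For each ideal $\mathfrak i$, this connection induces a Nash flat connection on $P\times\mathfrak g/\mathfrak i$. By the Jacobi identity, the bracket of $\mathfrak g/\mathfrak i$ is a horizontal tensor; compare [2, Proposition 3.13].

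### 3.2 Complexification

Let $V$ be a smooth connected complex quasi-projective variety defined over $\mathbf R$, with complex conjugation $c$.

**Definition 3.3.** A *real structure* on a flat complex vector bundle $(\mathcal E,D)$ over $V$ is an antilinear involution $\tilde c$ of $\mathcal E$ which covers $c$ and preserves $D$. The fixed vectors form a flat real bundle over $V(\mathbf R)$, called the *real part* of $\mathcal E$.

**Lemma 3.4.** *Let $(E,\nabla)$ be a Nash flat bundle on $M$, and let $t$ be a horizontal Nash tensor of $E$, possibly zero. There are a variety $V$ as above, an open embedding $M\subset V(\mathbf R)$, and a flat bundle $(\mathcal E,D)$ on $V$ with a real structure, such that the real part of $\mathcal E$ restricts to $(E,\nabla)$ and $t$ extends to a horizontal tensor of $\mathcal E$.*

*Proof.* We use the Artin–Mazur theorem [3, Theorem 8.4.4]. Given finitely many Nash functions on $M$, it identifies $M$ with an open subset of a nonsingular irreducible real algebraic set $Z$, in such a way that the functions become restrictions of polynomials. Apply it to the $x_i$ and to the entries of $\Pi$, the $A_i$ and $t$.

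Let $V$ be the smooth locus of the complex Zariski closure of $Z$. Then $M$ is Zariski dense in $V$, and $T_xV=T_xM\otimes\mathbf C$ for $x\in M$. Hence a regular function or form on $V$ that restricts to zero on $M$ is zero. So $\Pi$ is a projection on all of $V$, the formula of Definition 3.1 defines a flat connection $D$ on its image $\mathcal E$, and $Dt=0$. All the polynomials are real, so conjugation of coordinates is a real structure. ∎

The connection $D$ may have irregular singularities at infinity. This does not matter, since only its local system is used below.

### 3.3 The real Higgs field

A flat bundle is *semisimple* if its monodromy representation is completely reducible.

**Proposition 3.5.** *Let $(\mathcal E,D)$ be a semisimple flat bundle on $V$ with a real structure, and let $(E,\nabla)$ be its real part. There are a smooth Euclidean metric $h$ on $E$ and a smooth $\operatorname{End}(E)$-valued $1$-form $\vartheta$ on $V(\mathbf R)$ such that:*

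*(a) the connection $\nabla-\vartheta$ preserves $h$;*

*(b) $[\vartheta_v,\vartheta_w]=0$ for all tangent vectors $v,w$ at the same point;*

*(c) each $\vartheta_v$ annihilates every horizontal tensor of $\mathcal E$.*

*Proof.* Let $h_0$ be the Hermitian metric of Theorem A.1 and $\theta$ its Higgs field, so that $D=D^u+\theta+\theta^*$ with $D^u$ unitary. Let $v$ be tangent to $V(\mathbf R)$. Then $c_*v=v$, so $\theta_v$ commutes with $\tilde c$ by Lemma A.2(c). Therefore $\theta_v$ preserves $E$.

Put $\vartheta=2\theta|_{V(\mathbf R)}$ and $h=\operatorname{Re}h_0|_E$. The connection
$$D-2\theta=D^u+(\theta^*-\theta)$$
is unitary, because $\theta_v^*-\theta_v$ is skew-Hermitian. Along $V(\mathbf R)$ it preserves $E$, which gives (a). Statement (b) is the equation $\theta\wedge\theta=0$, and (c) is Lemma A.2(b). ∎

For a real vector space $W$, let $\mathcal S(W)$ be the symmetric space of inner products on $W$. An endomorphism $\xi$ of $W$ acts infinitesimally by
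$$(\xi\cdot k)(a,b)=-k(\xi a,b)-k(a,\xi b).$$

**Corollary 3.6.** *In the situation of Proposition 3.5, let $M$ be a connected open subset of $V(\mathbf R)$, and let $W$ be the space of horizontal sections of $E$ over $\widetilde M$. There is a smooth map $u\colon\widetilde M\to\mathcal S(W)$, equivariant for the monodromy, such that at every point $x$*
$$du(T_x\widetilde M)=\mathfrak a_x\cdot u(x),$$
*where $\mathfrak a_x$ is a commutative subalgebra of $\mathfrak{gl}(W)$ that annihilates the horizontal tensors of $\mathcal E$.*

*Proof.* In the flat trivialization $\widetilde M\times W$, the metric $h$ is an equivariant map $u$. For constant sections $a$ and $b$, statement (a) reads
$$v\big(h(a,b)\big)=-h(\vartheta_va,b)-h(a,\vartheta_vb).$$
That is, $du(v)=\vartheta_v\cdot u(x)$. Take $\mathfrak a_x=\vartheta(T_x\widetilde M)$. ∎

**Remark 3.7.** The real structure is essential. A closed Riemann surface of genus at least two is a projective curve, and its uniformizing local system, once complexified, comes from an algebraic connection on that curve. So the known restrictions on fundamental groups of complex varieties [4, 20] cannot exclude hyperbolic surfaces.

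## 4 Compact parallelized manifolds

### 4.1 The Levi factor

**Theorem 4.1.** *If a compact Nash manifold has a Nash parallelism of type $\mathfrak g$, then the Levi factor of $\mathfrak g$ is of compact type.*

*Proof.* Write the manifold as $P=\Gamma\backslash G$, with $G$ simply connected. Let $\mathfrak s$ be the quotient of $\mathfrak g/\operatorname{rad}\mathfrak g$ by the sum of its compact simple ideals, and assume $\mathfrak s\ne0$. Put $S=\operatorname{Aut}(\mathfrak s)^0$, and let $q\colon G\to S$ be the adjoint action on $\mathfrak s$. It is surjective.

Consider the connection induced on $P\times\mathfrak s$ by the reciprocal connection (Example 3.2). Over $G$, its horizontal sections are $g\mapsto q(g)^{-1}A$ with $A\in\mathfrak s$. So $W=\mathfrak s$, and the monodromy is $q|_\Gamma$. Apply Lemma 3.4, with $t$ the bracket, to obtain $V$ and $\mathcal E$.

*Step 1: $\mathcal E$ is semisimple.* Its monodromy group preserves the bracket, so it lies in $\operatorname{Aut}(\mathfrak s_{\mathbf C})$. It contains $q(\Gamma)$.

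The space $\Gamma\backslash G$ has a finite invariant measure, hence so does $\overline{q(\Gamma)}\backslash S$. As $S$ is semisimple without compact factors, Borel's density theorem [7] shows that $q(\Gamma)$ is Zariski dense in $S$. The Zariski closure of the monodromy group of $\mathcal E$ therefore has identity component $\operatorname{Aut}(\mathfrak s_{\mathbf C})^0$. It is reductive, so $\mathcal E$ is semisimple.

*Step 2: an equivariant map of nowhere maximal rank.* Let $u\colon G\to\mathcal S(\mathfrak s)$ be given by Corollary 3.6. Each $\mathfrak a_g$ annihilates the bracket. It thus consists of derivations, and is a commutative subalgebra of the Lie algebra of $S$.

Let $k_0$ be the inner product on $\mathfrak s$ defined by the Killing form and a Cartan involution. The orbit $X=S\cdot k_0$ is the symmetric space of $S$, and it is closed and totally geodesic in the Hadamard manifold $\mathcal S(\mathfrak s)$. The nearest point projection $r\colon\mathcal S(\mathfrak s)\to X$ is smooth and $S$-equivariant. Put $F=r\circ u$. Then
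$$F(\gamma g)=q(\gamma)F(g)\quad(\gamma\in\Gamma),\qquad dF(T_gG)=\mathfrak a_g\cdot F(g).$$

Suppose $dF$ were onto at some $g$. Then $X$ would have commuting Killing fields forming a frame near $F(g)$. Their inner products would be constant, so $X$ would be flat there. A symmetric space of noncompact type is nowhere flat. Hence $F$ has no regular point.

*Step 3: $F$ is surjective.* The function $g\mapsto\operatorname{dist}(F(g),q(g)k_0)$ is continuous and $\Gamma$-invariant. Since $P$ is compact, it is bounded by a constant $C$.

Let $S=KAN$ be an Iwasawa decomposition, with $K$ the stabilizer of $k_0$. The group $AN$ is simply connected and acts simply transitively on $X$. By Levi's theorem the map $\mathfrak g\to\mathfrak s$ splits, so there is a homomorphism $s\colon AN\to G$ with $q\circ s=\mathrm{id}$. Identifying $AN$ with $X$, we get a map $f=F\circ s\colon X\to X$ with
$$\operatorname{dist}(f(x),x)\le C\qquad\text{for all }x\in X.$$

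Let $y\in X$. On the sphere of radius $C+1$ about $y$, the geodesic homotopy from the identity to $f$ avoids $y$. By degree theory, $y$ lies in the image of $f$.

So $F$ is surjective, and by Sard's theorem it has a regular point. This contradicts Step 2. ∎

### 4.2 Locally symmetric spaces

**Theorem 4.2.** *Let $M$ be a closed, locally homogeneous, algebraizable Riemannian manifold. Then the Lie algebra of the isometry group of $\widetilde M$ has a Levi factor of compact type.*

*Proof.* Combine Proposition 2.6 and Theorem 4.1. ∎

**Theorem 4.3.** *A closed locally symmetric space is algebraizable if and only if its sectional curvature is nonnegative.*

*Proof.* If some sectional curvature is negative, the universal cover has a factor of noncompact type. Its isometry algebra then has a noncompact simple ideal, and Theorem 4.2 applies. The converse is Proposition B.1. ∎

**Remark 4.4.** In dimension three, these theorems show that closed manifolds modelled on $H^3$, $H^2\times\mathbf R$ or $\widetilde{\mathrm{SL}}_2$ are never algebraizable. Those modelled on $S^3$, $\mathbf R^3$ or $S^2\times\mathbf R$ always are. We claim nothing for Nil and Sol, whose isometry algebras are solvable.

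### 4.3 Complete submanifolds

**Corollary 4.5.** *Let $M\subset\mathbf R^N$ be a Nash submanifold of dimension $n\ge2$. The induced metric cannot be complete with constant negative curvature.*

*Proof.* The compact case follows from Theorem 4.3. Suppose that $M$ is noncompact and, after scaling, that $M=\Gamma\backslash H^n$. Then $M$ is closed in $\mathbf R^N$, since otherwise the curve selection lemma would give a divergent path of finite length. We use three standard semialgebraic bounds, with $C$ denoting various constants.

1. The volume of $M\cap\{|x|\le r\}$ is at most $Cr^n$, by Crofton's formula.
2. The second fundamental form has norm at most $C(1+|x|)^k$ for some $k$ [3, Proposition 2.6.2].
3. For large $r_0$, let $U$ be a component of $M\cap\{|x|\ge r_0\}$. Every loop in $U$ is freely homotopic, for each $r\ge r_0$, to a loop in $\{|x|=r\}$ of length at most $Cr$.

For the third bound, Hardt's triviality theorem [3, Section 9.3] provides a semialgebraic family of such loops. Their coordinate functions have a bounded number of intervals of monotonicity.

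Let $\Delta\subset\Gamma$ be the image of $\pi_1U$. Suppose $\Delta$ contains a hyperbolic element, of translation length $\ell$. The corresponding loops in (3) stay at distance at least $r-C$ from its closed geodesic. Projecting to the axis shows that their length is at least $\ell\cosh(r-C)$, a contradiction.

So $\Delta$ is trivial or parabolic, and
$$\Delta\backslash H^n=\mathbf R\times B,\qquad\text{with metric }dt^2+e^{2t}g_B,$$
for a complete flat manifold $B$. The set $U$ lifts isometrically to a closed noncompact domain with compact boundary in this manifold. The lift therefore contains a neighbourhood of an end.

If it contains $[t_0,\infty)\times B$, the volume of $M$ grows exponentially, contradicting (1). Otherwise $B$ is compact and the lift contains $(-\infty,t_0]\times B$. For large $T$, there is then a geodesic loop of $M$ of length at most $Ce^{-T}$ inside $\{|x|\le T+C\}$. By Fenchel's theorem its total curvature in $\mathbf R^N$, not counting the corner, is at least $\pi$. This contradicts (2). ∎

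## 5 Some flat bundles

Let $m$ be even and $\mathcal S=\mathcal S(\mathbf R^m)$. The trivial bundle $\mathcal S\times\mathbf R^m$ has a tautological metric and a canonical metric connection. The Euler form $\varepsilon$ of this connection is closed and invariant under $\mathrm{GL}_m^+(\mathbf R)$.

At the standard inner product $k_0$, tangent vectors are symmetric matrices, and the curvature is a constant multiple of their commutator. So $\varepsilon$ vanishes on commuting *symmetric* matrices. The next lemma removes the symmetry condition.

**Lemma 5.1.** *If $\xi_1,\dots,\xi_m\in\mathfrak{gl}_m(\mathbf R)$ commute, then $\varepsilon(\xi_1\cdot k,\dots,\xi_m\cdot k)=0$ for all $k\in\mathcal S$.*

*Proof.* The vector fields defined by the $\xi_i$ commute and preserve the closed form $\varepsilon$. By Cartan's formula, the function in the statement is independent of $k$. Its value is therefore unchanged when the $\xi_i$ are simultaneously conjugated by $\mathrm{GL}_m^+(\mathbf R)$.

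In a suitable positively oriented basis, the $\xi_i$ are block triangular, with diagonal blocks that are scalars or conformal $2\times2$ matrices. Conjugating by positive block scalar matrices and passing to the limit, we may assume that they are block diagonal. Their symmetric parts are then diagonal, hence commute. The vector $\xi_i\cdot k_0$ depends only on the symmetric part of $\xi_i$, so the value at $k_0$ is zero. ∎

**Theorem 5.2.** *An oriented Nash flat bundle $E$ on a Nash manifold $M$ has zero Euler class in $H^*(M,\mathbf R)$.*

*Proof.* We may assume that the rank $m$ is even. Take $V$ and $\mathcal E$ from Lemma 3.4. The socle filtration of $\mathcal E$ is canonical, so it is preserved by $\tilde c$. The associated graded bundle is thus semisimple and has a real structure. Its real part over $M$ is isomorphic to $E$ as a vector bundle, and we orient it accordingly.

Apply Corollary 3.6 to this graded bundle. The form $u^*\varepsilon$ descends to $M$, where it is the Euler form of a metric connection on $E$. It vanishes identically by Lemma 5.1. ∎

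**Corollary 5.3.** *A compact Nash manifold whose tangent bundle has a flat Nash connection has Euler characteristic zero.*

*Proof.* Pass to the orientation cover if necessary; it is again Nash. Then apply Theorem 5.2. ∎

This is Chern's conjecture for Nash affine connections. In the smooth category, Klingler [11] proved the conjecture for affine manifolds with a parallel volume form. Corollary 5.3 needs no volume form and also allows torsion, in which case the smooth statement is false [22].

## Appendix A. Harmonic metrics

Let $V$ be a smooth connected complex quasi-projective variety, with complex structure $J$, and let $(\mathcal E,D)$ be a flat complex bundle on $V$. A Hermitian metric $h$ determines a unique decomposition $D=D^u+\Psi$, with $D^u$ unitary and $\Psi$ a $1$-form with self-adjoint values. The *Higgs field* of $h$ is the $(1,0)$-part of $\Psi$:
$$\theta_v=\tfrac12(\Psi_v-i\Psi_{Jv}),\qquad\Psi_v=\theta_v+\theta_v^*.$$
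The metric is *pluriharmonic* if $\big((D^u)^{0,1}+\theta\big)^2=0$. This includes the equation $\theta\wedge\theta=0$.

Choose a smooth compactification of $V$ with normal crossing boundary. A pluriharmonic metric is *tame* if the components of $\theta$ in logarithmic frames have locally bounded eigenvalues. It is *pure imaginary* if, in addition, the eigenvalues of the residues are purely imaginary. These conditions do not depend on the compactification, and they pass to direct sums, duals and tensor products.

**Theorem A.1** (Corlette [6], Jost–Zuo [10]; in this form, Mochizuki [14]). *A flat bundle on $V$ has a tame pure imaginary pluriharmonic metric if and only if it is semisimple. On an irreducible bundle the metric is unique up to a positive constant.*

*In general, write $\mathcal E=\bigoplus\mathcal E_i\otimes W_i$, where the $\mathcal E_i$ are irreducible and pairwise non-isomorphic and the $W_i$ are vector spaces. Then these metrics are exactly the $\bigoplus h_i\otimes k_i$, where $h_i$ is the metric of $\mathcal E_i$ and $k_i$ is a constant Hermitian metric on $W_i$.*

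The following consequences are standard; compare [20].

**Lemma A.2.** *Let $\mathcal E$ be semisimple, and let $\theta$ be the Higgs field of a metric as in Theorem A.1.*

*(a) $\theta$ does not depend on the choice of the metric.*

*(b) $\theta$ annihilates every horizontal tensor of $\mathcal E$.*

*(c) If $V$ is defined over $\mathbf R$ and $\tilde c$ is a real structure on $\mathcal E$, then $\theta_v=\tilde c\,\theta_{c_*v}\,\tilde c$.*

*Proof.* (a) In the notation of Theorem A.1, $\theta=\bigoplus\theta_i\otimes1$.

(b) The induced metric on a tensor bundle of $\mathcal E$ is tame, pure imaginary and pluriharmonic, and its Higgs field is the natural action of $\theta$. Horizontal tensors lie in the trivial isotypic component. There the metric is constant, so the Higgs field is zero.

(c) Put $h'(a,b)=\overline{h(\tilde ca,\tilde cb)}$. Then $\Psi'_v=\tilde c\,\Psi_{c_*v}\,\tilde c$. Since $c_*J=-Jc_*$ and $\tilde c$ is antilinear, it follows that
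$$\theta'_v=\tilde c\,\theta_{c_*v}\,\tilde c.$$
Conjugating both the base and the bundle preserves the pluriharmonic equation. On a compactification defined over $\mathbf R$, it replaces the eigenvalues of the logarithmic components and of the residues by their conjugates. So $h'$ is again as in Theorem A.1, and $\theta'=\theta$ by (a). ∎

## Appendix B. Realization in nonnegative curvature

**Proposition B.1.** *A closed locally symmetric space $M$ of nonnegative curvature is algebraizable.*

*Proof.* We have $M=\Gamma\backslash(\mathbf R^k\times Y)$, with $Y$ a compact simply connected symmetric space. Let $L$ be the isometry group of $Y$. Each $\gamma\in\Gamma$ acts by
$$\gamma(x,y)=(B_\gamma x+b_\gamma,\ \psi(\gamma)y),\qquad\psi\colon\Gamma\to L.$$
Embed $Y$ as an orbit in an orthogonal representation of $L$. It becomes a Nash manifold on which $L$ acts algebraically, and its invariant metric is Nash.

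The image of $\Gamma$ in the Euclidean group is crystallographic, and the kernel is finite. By Bieberbach's theorem, $\Gamma$ has a normal subgroup $\Lambda$ of finite index that maps isomorphically onto a lattice of translations. Replacing $\Lambda$ by a multiple, we may assume that $\psi(\Lambda)$ is dense in a torus $T\subset L$. This torus is normalized by $\psi(\Gamma)$.

Choose a linear map $A\colon\mathbf R^k\to\operatorname{Lie}T$ with $\exp A=\psi$ on $\Lambda$. Each map $\operatorname{Ad}(\psi(\gamma))^{-1}AB_\gamma$ has the same property and depends only on the class of $\gamma$ in $\Gamma/\Lambda$. Let $\bar A$ be their average, and put $\Lambda'=|\Gamma/\Lambda|\,\Lambda$. Then
$$\operatorname{Ad}(\psi(\gamma))\bar A=\bar AB_\gamma\quad(\gamma\in\Gamma),\qquad\exp\bar A=\psi\quad\text{on }\Lambda'.$$

In the coordinates $(x,z)$ defined by $y=\exp(\bar Ax)z$, the action and the metric become
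$$\gamma(x,z)=\big(B_\gamma x+b_\gamma,\ \exp(-\bar Ab_\gamma)\psi(\gamma)z\big),\qquad|dx|^2+|dz+\bar A(dx)\cdot z|_Y^2.$$
In particular $\Lambda'$ acts trivially on $z$.

Identify $\mathbf R^k/\Lambda'$ with $(S^1)^k\subset\mathbf C^k$. Then the forms $dx_i$ are Nash, and affine automorphisms are monomial maps followed by rotations. So $Q=(S^1)^k\times Y$ has a Nash metric, and $M$ is its quotient by the finite group $\Gamma/\Lambda'$, acting freely by Nash isometries.

Finally, embed $Q$ equivariantly in a linear representation of this finite group by $p\mapsto(\gamma p)_\gamma$. A finite set of generating polynomial invariants separates orbits and is immersive where the action is free. It embeds $M$ as a Nash manifold, and the metric descends to a Nash metric. ∎
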